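# Flip dynamics for lozenge and domino tilings mixes diffusively in every simply connected domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the single-flip Glauber dynamics on lozenge or domino tilings of any simply connected domain of diameter $N$ has mixing time $O(N^2\log^7N)$. The constant is absolute, and an arbitrary floor and ceiling are allowed. The bound is optimal up to the logarithmic factor whenever the extreme height functions differ by order $N$. The proof uses neither limit shapes nor determinantal formulas.

## 1. Introduction

We treat lozenges ($m=3$) and dominoes ($m=4$) together.

* For $m=3$, orient the edges of the triangular lattice along three unit vectors $\hat e_1,\hat e_2,\hat e_3$ with sum zero.
* For $m=4$, orient the horizontal edges of $\mathbb Z^2$ from even to odd vertices, and the vertical edges from odd to even vertices.

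Every face is then a directed $m$-cycle. A *domain* $D$ is a union of faces bounded by a simple closed curve. We put the origin on its boundary. A *tiling* is a partition of the faces of $D$ into adjacent pairs. Its height function $h$ [Th] vanishes at the origin. Along an oriented edge it changes by $1-m$ if the edge is interior to a tile, and by $1$ otherwise. A *flip* changes $h$ by $\pm m$ at one interior vertex.

Fix height functions $h^-\le h^+$ of two tilings of $D$. The *flip dynamics* performs at rate 1 each flip that preserves $h^-\le h\le h^+$. Its stationary law $\pi$ is uniform. Taking $h^\pm$ extremal gives the usual unconstrained chain. Let $t_{\rm mix}$ be the time needed to reach total variation distance $1/4$ from the worst initial state.

### Previous results

The mean curvature heuristic (the "Lifshitz law") predicts that $t_{\rm mix}$ is of order $N^2$, up to logarithms, in a domain of diameter $N$.

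For general domains, polynomial bounds follow from Luby, Randall and Sinclair [LRS] and Randall and Tetali [RT]. Wilson [W] proved the bound $O(N^2\log N)$ for the nonlocal "tower" chain on lozenge tilings, and predicted the same order for flips. The best general bound for lozenge flips was $N^4\operatorname{polylog}N$, by Caputo, Martinelli, Simenhaus and Toninelli [CMST].

The exponent 2 was known in the following cases.

* Lozenges with approximately planar boundary heights: $O(N^2\log^{12}N)$, by Caputo, Martinelli and Toninelli [CMT]. They posed the nonplanar case as an open problem.
* Dominoes with almost planar boundary heights: $N^{2+o(1)}$, by Laslier and Toninelli [LT1].
* Lozenges with a smooth limit shape and no frozen region: $N^{2+o(1)}$, by Laslier and Toninelli [LT2].
* Lozenges in the hexagon: $N^{2+o(1)}$, by Aggarwal and Toninelli [AT].

### New results

**Theorem 1.** *There is an absolute constant $C$ with the following property. For lozenges and for dominoes, for every $N\ge2$, every domain of diameter at most $N$, and all $h^-\le h^+$,*
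$$t_{\rm mix}\le CN^2\log^7N .$$
*The inverse spectral gap is at most $CN^2\log^6N$.*

**Theorem 2.** *If moreover $H:=\max(h^+-h^-)/m\ge3$, then $t_{\rm mix}\ge H^3/(CN)$.*

Thus $t_{\rm mix}$ is of order $N^2$ up to logarithms whenever $H\asymp N$. This includes the Aztec diamond and all lozenge polygons with $H\asymp N$, whatever the singularities of their arctic curves. No regularity of the boundary is needed. We do not obtain the conjectured sharp order $N^2\log N$.

### Method

Tower moves in any direction give a covariance inequality with constant $N^2$ (Section 3). Converting it into an inequality for single flips is costly where towers are long, and near frozen regions they can be long in every direction. However, at any given place at most one direction is bad (Section 4). The inequalities for different directions can then be patched by conditional expectations (Section 5). Finally, we dominate the dynamics by a tilted Gibbs measure whose floor and tilt are slowly removed (Section 6).

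Several ingredients come from earlier work. Tower moves are from [LRS], and the rates we give them resemble those of [BF]. Concave column weights are from [W], and exponential weights for biased surfaces appear in [GPR]. A barrier with decreasing volume tilt is the central idea of [AT]; we use the tilted measure itself in place of its limit shape. The translation argument in Section 4 is a relative of the log-concavity results of [DDP, CP]. Theorem 2 adapts the volume-drift argument of [LT1].

Throughout, $C$ denotes absolute constants that may change from line to line. In proving Theorem 1 we may assume that $N$ is large, since bounded $N$ leaves finitely many chains.

## 2. Tilings as order ideals

### The poset

Define a directed graph $\mathbb L$, whose vertices we call *cubes*.

* For $m=3$, let $\mathbb L=\mathbb Z^3$, with steps $e_1,e_2,e_3$. The cube $c$ lies over the vertex $\sum c_i\hat e_i$, at level $c_1+c_2+c_3$. Put $p_0=(1,1,1)$.
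* For $m=4$, let $\mathbb L=\{(x,y,n)\in\mathbb Z^3:x\equiv\lceil n/2\rceil,\ y\equiv\lfloor n/2\rfloor \pmod 2\}$. The steps are $(\pm1,0,1)$ from even $n$ and $(0,\pm1,1)$ from odd $n$. The cube lies over $(x,y)$, at level $n$. Put $p_0=(0,0,4)$.

All paths are directed. The paths with given endpoints are obtained from any one of them by permuting its steps. For $m=4$, this means permuting the $x$-steps among themselves and the $y$-steps among themselves.

Let $P$ be the set of cubes lying over a vertex $v$ of $D$ at a level in $(h^-(v),h^+(v)]$. Write $c\le c'$ if there is a path from $c$ to $c'$ inside $P$. The following hold.

* **(P1)** If $c\le c'$, then every path of $\mathbb L$ from $c$ to $c'$ lies in $P$.
* **(P2)** The cubes of $P$ over one vertex form a chain $c<c+p_0<\cdots$.
* **(P3)** Paths in $P$ have at most $4N$ steps, and $|P|\le CN^3$.

To see this, note that height functions satisfy $h(v')\le h(v)+1$ on each oriented edge $v\to v'$ of $D$. Hence a path that lies over edges of $D$ and has both ends in $P$ lies in $P$. Cubes of $P$ lie over interior vertices, so going around a face gives (P2).

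Exchanging two consecutive steps ($m=3$), or two steps separated by one other ($m=4$), moves a path only within faces incident to its vertices. These exchanges generate all the permutations above, which gives (P1).

In a path of length $\ell$ some step occurs at least $\ell/4$ times. Performing these steps as early as possible and using (P1) gives $\ell/4\le N$. With (P2), this proves (P3).

Sending $h$ to the set of cubes of $P$ at level at most $h$ is the usual bijection from height functions between $h^-$ and $h^+$ to ideals (down-sets) of $P$. Flips add or remove one cube. We call $c\notin I$ *addable* if $I\cup\{c\}$ is an ideal, and $c\in I$ *removable* if $I\setminus\{c\}$ is an ideal. Put $\sigma_c=\mathbf 1_{\{c\in I\}}$.

### Blocks and measures

A *block* is a pair of ideals $F\subset F'$ of $P$, and we denote it by $Q=F'\setminus F$. It inherits (P1)–(P3). Its ideals $I$ correspond to the ideals $F\cup I$ of $P$ lying between $F$ and $F'$.

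A *field* $q$ is a real function on cubes that depends only on the underlying vertex. Put $\theta_c=e^{q(c)}$, and give ideals of $Q$ the law
$$\pi_Q^q(I)\propto\prod_{c\in I}\theta_c .$$
By the FKG inequality [FKG], increasing functions are positively correlated under $\pi^q_Q$. In particular, expectations of increasing functions increase with $F$ and with $F'$. Conditioning on the values of some of the $\sigma_c$ produces another block. It follows that such conditional expectations of increasing functions are increasing.

Set $\nabla_cf(I)=f(I\cup\{c\})-f(I)$ if $c$ is addable, and $\nabla_cf(I)=0$ otherwise. Define
$$\nu(f)=\sum_{c\in Q}\mathbb E[\nabla_cf].$$

We use the following fields $q_\varepsilon$. For $m=3$, let $q_\varepsilon=\varepsilon/N$. For $m=4$, put $M=10N$, $u=(x+y)/M$ and $k=(y-x)/M$, and let
$$q_\varepsilon=\frac{\gamma(u,k)}M,\qquad \gamma(u,k)=\frac{\varepsilon\cosh u\cosh k}{\sqrt{1+\varepsilon^2\cosh^2u\cosh^2k}} .$$
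In both cases, for $0\le\varepsilon\le1$ and within distance $N$ of $D$,
$$\frac{\varepsilon}{CN}\le q_\varepsilon\le \frac{C\varepsilon}N,\qquad 0\le\partial_\varepsilon q_\varepsilon\le \frac CN,\qquad |\operatorname{grad}q_\varepsilon|\le \frac{C\varepsilon}{N^2}.\tag{1}$$
Let
$$L=\lceil400\log N\rceil,\qquad \varepsilon_0=\delta/L,$$
where the small absolute constant $\delta$ is fixed in Section 4. In Sections 3–5, $Q$ is any block and, unless stated otherwise, the field is $q_\varepsilon$ with $0\le\varepsilon\le\varepsilon_0$.

### Directions and towers

For $m=3$, a *direction* is $d\in\{1,2,3\}$. The $d$-step is $e_d$, and the period is $p_d=e_d$. For $m=4$, a direction is $d=(s,s')\in\{\pm1\}^2$. The $d$-steps are $(s,0,1)$ and $(0,s',1)$, and the period is $p_d=(s,s',2)$.

Translations by $p_d$ and $p_0$ are automorphisms of $\mathbb L$, and there is always a path from $z+p_d$ to $z+p_0$. The $d$-steps partition $\mathbb L$ into *$d$-lines*. A *$d$-tower* is a nonempty finite segment of a $d$-line. It is the only path between its ends.

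When $c$ is addable to an ideal $I$ of $Q$, define:

* $a_d(I,c)$, the largest size of a $d$-tower in $Q$ with top $c$ that can be removed from $I\cup\{c\}$;
* $b_d(I,c)$, the largest size of a $d$-tower in $Q$ with bottom $c$ that can be added to $I$.

We use directions in pairs:
$$m=3:\quad \mathcal D_1=\{1,2\},\quad \mathcal D_2=\{1,3\},\quad \mathcal D_3=\{2,3\};$$
$$m=4:\quad \mathcal D_1=\{\pm(1,1)\},\quad \mathcal D_2=\{\pm(1,-1)\}.$$
The two directions of a pair have no step in common. Each direction of $\mathcal D_1$ is absent from exactly one other pair.

## 3. A covariance inequality from tower moves

Let $c$ be addable to an ideal $I$ of $Q=F'\setminus F$. Call $z\in P\setminus Q$ a *contact* for $(I,c)$ if either

* $c\to z$ is a step and $z$ is addable to $F\cup I\cup\{c\}$ in $P$, or
* $z\to c$ is a step and $z$ is removable from $F\cup I$ in $P$.

Let $\kappa(I,c)=1$ if a contact exists, and $\kappa(I,c)=0$ otherwise. A function $G$ on ideals of $Q$ is *admissible* if
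$$\nabla_cG(I)\le N^{-2}+\kappa(I,c)\qquad\text{whenever $c$ is addable to $I$.}$$
Admissibility is preserved by restriction to a smaller block.

**Proposition 3.** *For each pair $\mathcal D_j$, each increasing $f$ and each admissible $G$,*
$$\operatorname{Cov}(f,G)\le C\sum_{d\in\mathcal D_j}\sum_{c\in Q}\mathbb E[a_db_d\nabla_cf].$$

**Proof.** *Step 1: summation by parts.* Call $z\in Q\setminus I$ *$d$-addable* if $\{w\in Q\setminus I:w\le z\}$ lies in the $d$-line of $z$. Equivalently, $z$ is the top of a $d$-tower that can be added to $I$. Dually, $z\in I$ is *$d$-removable* if $\{w\in I:w\ge z\}$ lies in the $d$-line of $z$.

Suppose that rates $r_d\in[C^{-1},C]$ satisfy
$$r_d(z')=\theta_zr_d(z)\quad\text{for each $d$-step }z\to z'.\tag{2}$$
Define
$$\Phi_d(I)=\sum_{z\ d\text{-removable}}r_d(z)-\sum_{z\ d\text{-addable}}\theta_zr_d(z).$$
If a tower $T$ with bottom $z$ and top $z'$ can be added to $I$, then (2) gives $\pi^q_Q(I\cup T)r_d(z)=\pi^q_Q(I)\theta_{z'}r_d(z')$. Summing over such pairs $(I,T)$,
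$$\mathbb E[f\Phi_d]=\sum_{(I,T)}\pi_Q^q(I)\,\theta_{z'}r_d(z')\,\bigl(f(I\cup T)-f(I)\bigr).\tag{3}$$
In particular $\mathbb E\Phi_d=0$.

Write each difference in (3) as a sum over single additions. The addition $(I,c)$ occurs in $a_d(I,c)b_d(I,c)$ terms. Since $\theta\ge1$, adding cubes does not decrease $\pi_Q^q$. So for increasing $f$,
$$\operatorname{Cov}(f,\Phi_d)\le C\sum_c\mathbb E[a_db_d\nabla_cf].$$
It therefore suffices to choose the rates so that, whenever $c$ is addable,
$$\sum_{d\in\mathcal D_j}\nabla_c\Phi_d(I)\ge C^{-1}\bigl(N^{-2}+\kappa(I,c)\bigr).\tag{4}$$
Indeed, $C\sum_d\Phi_d-G$ is then increasing, and FKG finishes the proof.

*Step 2: the effect of adding $c$.* The cube $c$ changes from $d$-addable to $d$-removable. This increases $\Phi_d$ by $(1+\theta_c)r_d(c)$. Other cubes on its line keep their status. A cube $z$ off the line may become $d$-addable, at cost $\theta_zr_d(z)$, or cease to be $d$-removable, at cost $r_d(z)$. Call such a cube a *loss*.

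Suppose $z$ becomes $d$-addable. Then $c<z$. By (P1), every path from $c$ to $z$ lies, apart from $c$, in the line of $z$. So in every such path the first step is not a $d$-step and all later steps are. Since steps can be permuted, the path has one step if $m=3$, and at most two if $m=4$. The dual statement holds for cubes that cease to be $d$-removable.

This leaves four possible losses. They are the cubes $z^\pm$ in the two rows for each model below. Positions are relative to $c$.

| case | $z^-$ | $w$ | $z^+$ |
|---|---|---|---|
| $m=3$, $d=1$ | $-e_3$ | $e_2-e_3$ | $e_2$ |
| | $-e_2$ | $e_3-e_2$ | $e_3$ |
| $m=4$, $d=(1,1)$, $c$ at even level | $(-1,1,-2)$ | $(-2,1,-1)$ | $(-1,0,1)$ |
| | $(0,1,-1)$ | $(-1,2,1)$ | $(-1,1,2)$ |

The other cases follow by symmetry. For $m=4$, use reflections and the automorphism $(x,y,n)\mapsto(y+1,x,n+1)$.

In each row there is a path from $z^-$ to $z^+$ through $c$, and another through $w$. The cube $w$ lies on neither of the $d$-lines of $z^\pm$.

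Call $z^\pm$ *active* if it is a loss or a contact. The two cubes in a row cannot both be active. If they were, (P1) would give $z^-<w<z^+$ in $P$. Activity of $z^+$ would force $w\in F\cup I$, while activity of $z^-$ would force $w\notin F\cup I$.

So each row contains at most one loss. A contact is joined to $c$ by a step which, for some $d\in\mathcal D_j$, is not a $d$-step. It therefore appears in a row for that $d$, and this row contains no loss.

As we check below, the two possible losses in a row have the same cost, which is at least $C^{-1}$. Hence (4) follows once the gain at $c$ minus the costs of both rows, summed over $d\in\mathcal D_j$, is at least $C^{-1}N^{-2}$.

*Step 3: rates for lozenges.* Here $\theta$ is constant. Take $d=1$; the other directions are symmetric. Put
$$\xi=c_1-\tfrac12(c_2+c_3),\qquad \ell=c_2-c_3,\qquad \phi(\ell)=10-\ell^2/N^2,\qquad r_1(c)=\theta^{\xi}\phi(\ell).$$
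These rates satisfy (2), and they lie in $[C^{-1},C]$ near $D$. The costs of the two rows are $\theta^{\xi+1/2}\phi(\ell\pm1)$. Since $1+\theta\ge2\sqrt\theta$, the gain minus the costs is at least
$$\theta^{\xi+1/2}\bigl(2\phi(\ell)-\phi(\ell+1)-\phi(\ell-1)\bigr)=2\theta^{\xi+1/2}N^{-2}.$$

*Step 4: rates for dominoes.* The reflection $x\mapsto-x$ exchanges $u$ with $k$ and $\mathcal D_1$ with $\mathcal D_2$, and it preserves $\gamma$. So it suffices to treat $d=\pm(1,1)$. We work in the region $|u|,|k|\le1/4$, which contains all relevant vertices. Put
$$\rho(u,k)=\sqrt{\operatorname{sech}^2k+\varepsilon^2\cosh^2u},\qquad R_\pm=\rho\pm\varepsilon\sinh u .$$
Direct differentiation gives
$$\partial_u\log R_\pm=\pm\frac{\varepsilon\cosh u}{\rho}=\pm\gamma .$$
Also $\partial_k^2\rho\le-1/2$ for small $\varepsilon$, since $(\operatorname{sech})''\le-0.8$ on $[-1/4,1/4]$.

Let $\eta=1/(2M)$. A $d$-line projects to a zigzag in $\mathbb Z^2$. Its edge midpoints have a constant value $k=k_0$, and its vertices alternate between $k_0+\eta$ and $k_0-\eta$.

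Assign numbers $R(e)$ to the edges of each zigzag as follows. On one edge, use the value of $R_\pm$ at the midpoint, with the sign of $d$. Then require $R(e')=\theta_vR(e)$ when $e'$ follows $e$ at the vertex $v$. At $v=(u,k_0\pm\eta)$,
$$q_\varepsilon(v)-\int_{u-\eta}^{u+\eta}\gamma(t,k_0)\,dt=\pm\frac\eta M\,\partial_k\gamma(u,k_0)+O(\varepsilon M^{-3}).$$
The signs alternate, so two consecutive errors sum to $O(\varepsilon M^{-3})$. Therefore, on every edge of the zigzag,
$$R(e)=R_\pm(\text{midpoint of }e)+O(\varepsilon M^{-2}).$$

Let $r_d(z)$ be the value of $R$ on the edge by which the $d$-line enters $z$. Then (2) holds, and $\theta_zr_d(z)$ is the value on the edge by which it leaves.

Let $c$ lie over $(u,k)$. The gain at $c$ is the sum of $R$ on the two edges with midpoints $(u\pm\eta,k-s\eta)$. From the table, the costs of the two rows are the values of $R$ on the edges with midpoints $(u\pm\eta,k+3s\eta)$. Here $s=1$ in the tabulated case, and $s$ changes sign when $d$ is reversed or the parity of $c$ changes.

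The terms $\varepsilon\sinh(u\pm\eta)$ cancel between gains and costs. Summing over $d=\pm(1,1)$ leaves
$$\sum_{u'=u\pm\eta}\bigl[\rho(u',k-\eta)+\rho(u',k+\eta)-\rho(u',k-3\eta)-\rho(u',k+3\eta)\bigr]-O(\varepsilon M^{-2}).$$
Each bracket is at least $4\eta^2=M^{-2}$. Since $\varepsilon\le\varepsilon_0$ is small for large $N$, this proves (4). ∎

## 4. Each cube has at most one bad direction

Fix $c\in Q$, and let $\mathbb P_c$ be the law conditioned on $c$ being addable. It is the measure of the block $Q_c$ consisting of the cubes of $Q$ incomparable with $c$. Define two events:

* $B_d^t$: the tower from $c$ to $c+tp_d$ lies in $Q$ and can be added to $I$;
* $A_d^t$: the tower from $c-tp_d$ to $c$ lies in $Q$ and can be removed from $I\cup\{c\}$.

**Lemma 4.** *If $\mathbb P_c(B_d^1)\le1/2$, then $\mathbb P_c(b_d>2L)\le N^{-100}$. If $\mathbb P_c(A_d^1)\le1/2$, then $\mathbb P_c(a_d>2L)\le N^{-100}$.*

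**Proof.** We begin with a translation inequality, valid for any block $X$, any field $q$, and $p\in\{p_d,p_0\}$. Let
$$X^-=\{z\in X:z<z+p\text{ in }X\},\qquad X^+=X^-+p.$$
If $w\le z$ in $X$ and $z\in X^-$, there is a path from $w$ to $z+p$ through $w+p$, and it lies in $X$ by (P1). Together with the dual observation, this shows that $X^-$ is a down-set, $X^+$ is an up-set, and translation by $p$ is an order isomorphism between them.

Put $q'=q(\cdot+p)$. For $S\subset X\setminus X^+$ and increasing $g$,
$$\mathbb E^q_X\bigl[g(I\cap X^+)\mid S\subset I\bigr]\le\mathbb E_X^{q'}\bigl[g((I\cap X^-)+p)\bigr].\tag{5}$$
Indeed, by FKG the left side increases if we condition further on $X\setminus X^+\subset I$. Then $(I\cap X^+)-p$ has law $\pi^{q'}_{X^-}$. This is $\pi_X^{q'}$ conditioned on the decreasing event $I\subset X^-$, so FKG gives (5).

Now take $X=Q_c$. We may assume $c\le c+Lp_d$ in $Q$, since otherwise $b_d\le2L$ always. For $1\le t\le L$ we then have
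$$B_d^t=\{S_t\subset I\},\qquad S_t=\{z\in X:z\le c+tp_d\}.$$
We need two facts about these sets.

(a) *For $p\in\{p_d,p_0\}$, the set $S_1$ is disjoint from $X^+$.* Otherwise $z<z+p\le c+p_d$ for some $z\in X$. There is then a path in $\mathbb L$ from $z+p_d$ to $c+p_d$, hence one from $z$ to $c$. Extend the latter to $c+p_d$. By (P1) it lies in $Q$, so $z\le c$, a contradiction.

(b) *For $p=p_d$ and $t<L$, we have $S_t\subset X^-$ and $S_t+p\subset S_{t+1}$.* For $z\in S_t$, (P1) gives $z<z+p\le c+(t+1)p$ in $Q$. It remains to check that $z+p$ is incomparable with $c$. If $z+p\le c$, then $z\le c$. If $z+p\ge c$, then $z+p$ lies on the line of $c$; so does $z$, which is then comparable with $c$. Both contradict $z\in X$.

By (a), (b) and (5),
$$\mathbb P_c^q(B_d^{t+1})\le\mathbb P_c^q(B_d^1)\,\mathbb P_c^{q'}(B_d^t).$$
Iterating with $q_i=q(\cdot+ip_d)$ gives
$$\mathbb P_c^q(B_d^L)\le\prod_{i=0}^{L-1}\mathbb P_c^{q_i}(B_d^1).\tag{6}$$

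For lozenges $q_i=q$. For dominoes we must compare the factors. Apply (5) with $p=p_0$, $S=S_1$ and $g$ equal to cardinality. Every field is invariant under $p_0$, and $|X\setminus X^+|\le CN^2$ by (P2). Thus, for every field,
$$\sum_{z\in X}\operatorname{Cov}(\mathbf 1_{B_d^1},\sigma_z)\le \mathbb E\bigl[|I|\,\big|\,B_d^1\bigr]-\mathbb E|I|\le CN^2.$$
Each term of the sum is nonnegative. Interpolating linearly from $q=q_\varepsilon$ to $q_i$ and using (1),
$$\bigl|\mathbb P_c^{q_i}(B_d^1)-\mathbb P_c^q(B_d^1)\bigr|\le CN^2\max_X|q_i-q|\le CL\varepsilon_0=C\delta .$$
Fix $\delta$ so that this is at most $1/4$. Then (6) gives
$$\mathbb P_c(b_d>2L)\le\mathbb P_c(B_d^L)\le(3/4)^L\le N^{-100}.$$

The sign of the field was not used, so reversing the order proves the second statement. ∎

Call $c$ *$d$-bad* if $\mathbb P_c(A_d^1)>1/2$ and $\mathbb P_c(B_d^1)>1/2$. This property depends on the block and the field, but not on the random ideal.

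**Lemma 5.**

1. *If $c$ is not $d$-bad, then $\mathbb P_c(\min(a_d,b_d)>2L)\le N^{-100}$.*
2. *If $c$ is $d'$-bad and $d\ne d'$, then $c$ is not $d$-bad, and $\mathbb P_c(\max(a_d,b_d)>2L)\le2N^{-100}$.*

**Proof.** Part 1 is immediate from Lemma 4.

For part 2, we claim that $A_{d'}^1\cap B_d^1=\emptyset$ whenever $d\ne d'$. Suppose both events hold. By (P1), the cube $w=c-p_{d'}+p_d$ satisfies $c-p_{d'}<w<c+p_d$ in $Q$. It has the same level as $c$ and differs from $c$, so it lies on no line through $c$. Then $B_d^1$ forces $w\in I$, while $A_{d'}^1$ forces $w\notin I$. This proves the claim.

Hence, if $c$ is $d'$-bad, both $A_d^1$ and $B_d^1$ have probability less than $1/2$. Apply Lemma 4. ∎

## 5. Patching the directions

**Proposition 6.** *There is $K\le CL^6$ such that, for every block, every $\varepsilon\in[0,\varepsilon_0]$, every increasing $f$ with values in $[0,1]$, and every admissible $G$,*
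$$\operatorname{Cov}(f,G)\le K\nu(f)+N^{-90}.$$

**Proof.** Let $J\le3$ be the number of pairs of directions. Partition $Q$ into $U_1,\dots,U_J$ as follows. The set $U_1$ consists of the cubes that are not $d$-bad for either $d\in\mathcal D_1$. Any other cube is $d'$-bad for a unique $d'\in\mathcal D_1$, and we put it in the $U_j$ with $d'\notin\mathcal D_j$.

Write $U_{\le j}=U_1\cup\dots\cup U_j$, and let $\mathcal F_j$ be generated by the $\sigma_c$ with $c\in Q\setminus U_{\le j}$. Set $f_j=\mathbb E[f\mid\mathcal F_j]$, so that $f_0=f$ and $f_J=\mathbb Ef$. Each $f_j$ is increasing, takes values in $[0,1]$, and satisfies $\nabla_cf_j=0$ for $c\in U_{\le j}$.

*One step.* We claim that if $G'$ is admissible on every atom of $\mathcal F_j$, then
$$\mathbb E[(f_{j-1}-f_j)G']\le CL^2\nu(f_{j-1})+CN^{-94}.\tag{7}$$
The left side is $\mathbb E\operatorname{Cov}(f_{j-1},G'\mid\mathcal F_j)$. Each atom is a block, so Proposition 3 with the pair $\mathcal D_j$ bounds it by
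$$C\sum_{d\in\mathcal D_j}\sum_{c\in U_j}\mathbb E[a_d'b_d'\nabla_cf_{j-1}].\tag{8}$$
Here $a'_d\le a_d$ and $b'_d\le b_d$ count only towers contained in $U_{\le j}$. By (P3), always $a'_db'_d\le CN^2$.

For $j\ge2$, Lemma 5(2) shows that the terms with $\max(a'_d,b'_d)>2L$ contribute at most $CN^2|Q|N^{-100}$ to (8). This gives (7).

For $j=1$, suppose $a'_d+b'_d>4L+1$ at $(I,c)$. The two towers together contain at least $4L+1$ cubes, all in $U_1$. Let $c'$ be the $(2L+1)$-st from the bottom. Adding or removing cubes along these towers produces an ideal $I'$ to which $c'$ is addable, with
$$\min\bigl(a_d(I',c'),b_d(I',c')\bigr)>2L .$$
The map $(I,c)\mapsto(I',c')$ is at most $CN$-to-one. Also $\pi^q_Q(I)\le C\pi^q_Q(I')$, by (1) and (P3). By Lemma 5(1), these terms contribute at most $CN^3|Q|N^{-100}\le CN^{-94}$ to (8). All other terms have $a'_db'_d\le CL^2$. This proves (7).

*Gradients grow by a small factor.* Define
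$$\Psi_j=\sum_{z\in Q\setminus U_{\le j}}\bigl(\mathbf 1_{\{z\text{ addable}\}}-\theta_z^{-1}\mathbf 1_{\{z\text{ removable}\}}\bigr).$$
For every function $g$,
$$\sum_{z\in Q\setminus U_{\le j}}\mathbb E[\nabla_zg]=-\mathbb E[g\Psi_j].$$
Within an atom of $\mathcal F_j$, adding a cube $c$ changes the term indexed by $z$ only if $z$ is a contact. There are at most six contacts, and each term changes by at most 1. So $\Psi_j/6$ is admissible on each atom, and (7) gives
$$\nu(f_j)=-\mathbb E[f_{j-1}\Psi_j]+\mathbb E[(f_{j-1}-f_j)\Psi_j]\le(1+CL^2)\,\nu(f_{j-1})+CN^{-94}.\tag{9}$$

Finally,
$$\operatorname{Cov}(f,G)=\sum_{j=1}^J\mathbb E[(f_{j-1}-f_j)G].$$
Apply (7) to each term, and then (9) at most twice. The result is at most $CL^6\nu(f)+CL^4N^{-94}$. ∎

## 6. Proof of Theorem 1

Let $\mathcal L$ be the generator of the unbiased flip dynamics on ideals of $P$, and put $\mathcal P_t=e^{t\mathcal L}$. Give each cube two rate-one clocks. One adds it if it is addable, and the other removes it if it is removable. This couples all initial states and preserves inclusion. In particular, $\mathcal P_t$ preserves increasing functions.

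For an ideal $F$, let $\pi_{F,\varepsilon}$ be the law with field $q_\varepsilon$ on ideals of $P$ containing $F$. It corresponds to the block $Q=P\setminus F$. Let $g$ be increasing with values in $[0,1]$. With expectations under $\pi_{F,\varepsilon}$, put
$$\beta(g)=\sum_{z\in F}\mathbb E\bigl[\chi_z\,(g(I)-g(I\setminus\{z\}))\bigr]\ge0,\qquad \chi_z=\mathbf 1_{\{z\text{ removable in }P\}}.$$
Pairing each addition in $Q$ with its reverse and using (1),
$$-\pi_{F,\varepsilon}(\mathcal Lg)=\sum_{c\in Q}(\theta_c-1)\mathbb E[\nabla_cg]+\beta(g)\ge\frac{\varepsilon}{CN}\,\nu(g)+\beta(g).\tag{10}$$

### Phase 1: lowering the floor

Take $\varepsilon=\varepsilon_0$ and omit it from the notation. Let $z$ be maximal in $F$. The ideals that contain $F\setminus\{z\}$ but not $z$ are exactly the sets $I\setminus\{z\}$ with $I\supset F$ and $\chi_z(I)=1$. Put $\alpha_z=1/(\theta_z+\mathbb E\chi_z)\le1$. Then
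$$\begin{aligned}\pi_F(g)-\pi_{F\setminus\{z\}}(g)&=\alpha_z\,\mathbb E\bigl[\chi_z\,(\mathbb Eg-g(I\setminus\{z\}))\bigr]\\&=\alpha_z\,\mathbb E\bigl[\chi_z\,(g(I)-g(I\setminus\{z\}))\bigr]+\operatorname{Cov}(g,-\alpha_z\chi_z).\end{aligned}$$
Adding $c$ can destroy the removability of at most three cubes of $F$, and each of them is a contact. So $-\frac13\sum_z\alpha_z\chi_z$ is admissible. By Proposition 6,
$$\sum_{z\text{ maximal in }F}\bigl(\pi_F(g)-\pi_{F\setminus\{z\}}(g)\bigr)\le\beta(g)+3K\nu(g)+3N^{-90}.\tag{11}$$

Let $(F_s)$ be the Markov chain that starts from $F_0=P$ and deletes each maximal cube at rate $\lambda=\varepsilon_0/(C_1NK)$, where $C_1$ is a large absolute constant. Let $f$ be increasing with values in $[0,1]$, and put $g=\mathcal P_{t-s}f$. Write $\mathbf E$ for expectation over $(F_s)$. By (10) and (11),
$$\frac d{ds}\mathbf E\,\pi_{F_s}(\mathcal P_{t-s}f)=\mathbf E\Bigl[-\pi_{F_s}(\mathcal Lg)-\lambda\sum_z\bigl(\pi_{F_s}(g)-\pi_{F_s\setminus\{z\}}(g)\bigr)\Bigr]\ge-3N^{-90}.$$
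The measure $\pi_{F_0}$ is the point mass at the full ideal $P$. Integrating,
$$\mathcal P_tf(P)\le\pi_{\emptyset,\varepsilon_0}(f)+\mathbf P(F_t\ne\emptyset)+3tN^{-90}.$$

Each cube waits an independent exponential time of rate $\lambda$ after it becomes maximal. So the time at which $F_s$ becomes empty is the maximum, over paths in $P$, of the sum of the waiting times along the path. There are at most $|P|3^{4N+1}$ paths, each with at most $4N+1$ cubes. An exponential moment bound gives
$$\mathbf P(F_t\neq\emptyset)\le|P|\,6^{4N+1}e^{-\lambda t/2}.$$
Hence, with $t_1=20N/\lambda\le CN^2L^7$,
$$\mathcal P_{t_1}f(P)\le\pi_{\emptyset,\varepsilon_0}(f)+N^{-80}.\tag{12}$$

### Phase 2: removing the tilt

Now $F=\emptyset$. We have $\partial_\varepsilon\pi_{\emptyset,\varepsilon}(g)=\operatorname{Cov}(g,W)$, where $W=\sum_c\partial_\varepsilon q_\varepsilon(c)\,\sigma_c$. By (1), $W/(CN)$ is admissible. Proposition 6 gives
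$$\partial_\varepsilon\pi_{\emptyset,\varepsilon}(g)\le CNK\nu(g)+CN^{-89}.$$
Let $\varepsilon(s)=\varepsilon_0e^{-s/\tau}$, where $\tau=C_2N^2K$ and $C_2$ is a large absolute constant. By (10),
$$\frac d{ds}\pi_{\emptyset,\varepsilon(s)}(\mathcal P_{t-s}f)\ge-N^{-89}.$$

Take $t_2=10\tau\log N\le CN^2L^7$. Then $\varepsilon(t_2)\le N^{-10}$. By (1) and (P3), the density of $\pi_{\emptyset,\varepsilon(t_2)}$ with respect to $\pi$ is at most $\exp(CN^{-8})$. Therefore
$$\pi_{\emptyset,\varepsilon_0}(\mathcal P_{t_2}f)\le\pi(f)+CN^{-8}.\tag{13}$$

### Conclusion

Put $t_*=t_1+t_2$. Apply (12) to $\mathcal P_{t_2}\sigma_c$, and then (13). For every $c\in P$,
$$\mathcal P_{t_*}\sigma_c(P)\le\pi(\sigma_c)+CN^{-8}.$$
Reversing all edges of the planar lattice gives a congruent oriented lattice and replaces $h$ by $-h$. So we also have
$$\mathcal P_{t_*}\sigma_c(\emptyset)\ge\pi(\sigma_c)-CN^{-8}.$$

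Sum over $c$. The coupled chains started from $P$ and $\emptyset$ differ at time $t_*$ with probability at most $CN^{-5}\le N^{-4}$. All other chains lie between these two. Hence $t_{\rm mix}\le t_*\le CN^2\log^7N$.

By the Markov property, the worst-case distance from $\pi$ at time $jt_*$ is at most $N^{-4j}$. So the spectral gap is at least $4\log N/t_*$. ∎

## 7. Proof of Theorem 2

Let $j=\lfloor(H-1)/2\rfloor\ge1$. By (P2), there is a cube $c$ with $c-jp_0<c<c+jp_0$ in $P$. Let $Q=\{z\in P:z\le c+jp_0\}$, with zero field. Let $(I_t)$ be the flip dynamics on ideals of $Q$, started from $Q$. Under the coupling of Section 6, it is contained in the dynamics on $P$ started from $P$.

Fix a direction $d$ and take $r_d\equiv1$. Step 2 of Proposition 3 shows that $\Phi_d$ is increasing, since the gain is 2 and there are at most two losses. Every $d$-removable cube of the full ideal $Q$ lies in a tower ending at $c+jp_0$. Hence
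$$\Phi_d\le\Phi_d(Q)\le4N+1 .$$

The density $\varrho_t$ of the law of $I_t$ with respect to the uniform measure is increasing, by reversibility and monotonicity. Keeping only towers of size one in (3),
$$-\frac d{dt}\mathbf E|I_t|=\nu(\varrho_t)\le\mathbb E[\varrho_t\Phi_d]\le4N+1 .$$

Choose three linearly independent periods $p,p',p''$ among the $p_d$. By (P1), the cubes $c+ip+i'p'+i''p''$ with $i,i',i''\ge0$ and $i+i'+i''\le j$ lie between $c$ and $c+jp_0$. There are at least $j^3/6$ of them, and they are all absent from $I_t$ when $c$ is. By Markov's inequality, the chain started from $P$ lacks $c$ at time $t$ with probability at most $6(4N+1)t/j^3$.

By symmetry, the same bound holds for the probability that the chain started from $\emptyset$ contains $c$. For $t<j^3/(24(4N+1))$, these two laws are at distance more than $1/2$, so one of them is at distance more than $1/4$ from $\pi$. ∎
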